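\documentclass[reqno,12pt]{amsart}
\usepackage[letterpaper,hmargin=1in,vmargin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand \R {\mathbb{R}}
\newcommand \Oh {\mathcal{O}}
\newcommand \V {\mathcal{V}}
\newcommand \Hc {\mathcal{H}}
\newcommand \E {\mathcal{E}}
\newcommand \D {\partial}
\newcommand \eps {\varepsilon}
\newcommand \HS {\mathrm{HS}}
\DeclareMathOperator \re {Re}
\DeclareMathOperator \im {Im}
\DeclareMathOperator \supp {supp}
\DeclareMathOperator \Op {Op}
\DeclareMathOperator \tr {tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title{Escape rates and resonance free strips for general trapping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compactly supported perturbation of the Euclidean metric on $\R^n$, $n$ odd, has a resonance free strip whenever the escape rate of its geodesic flow exceeds $\frac34(n-1)$ times the maximal expansion rate. No hyperbolicity or other structure is required of the trapped set. For every positive escape rate we also improve the fractal Weyl bound of Dyatlov and Galkowski. Both results come from a Hilbert--Schmidt estimate for the wave group which holds beyond twice the Ehrenfest time.
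\end{abstract}

\maketitle

\section{Introduction}

Suppose that geodesics leave a bounded region at a fast enough exponential rate. Must the scattering resonances then stay away from the real axis? To our knowledge, every resonance free strip obtained so far in the presence of trapping uses a geometric description of the trapped set, and it has been open whether a condition on rates alone can suffice. We show that it can. Here is an example.

Let $(y,\theta)$ be polar coordinates on $\R^2$, let $z\in\R^{n-2}$, and put
\begin{equation}\label{e:example}
g_0=dy^2+w(y,z)^2d\theta^2+dz^2.
\end{equation}
Take $w=y$ near $y=0$ and outside a compact set, $w=1+(y-1)^3+y|z|^2/2$ near $(y,z)=(1,0)$, and $\D_yw>0$ away from that point. The only trapped geodesic is a circle, and it is degenerate. Small perturbations which are even in $z$ produce trapped sets on which the flow need not be hyperbolic or integrable. For odd $n\ge7$ our first theorem gives all these metrics a resonance free strip, and one does not have to find out what the trapped set is (see \S\ref{s:example}).

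More generally, let $g$ be any smooth metric on $\R^n$ which is Euclidean for $|x|\ge r_0$. Let $\Delta$ be its nonnegative Laplacian, $\varphi_t$ its unit speed geodesic flow, and $\mu$ the Liouville measure on $S^*\R^n$. Put
\[
\V(t)=\mu\{\rho\in S^*\R^n:\ |x(\rho)|\le r_0,\ |x(\varphi_t\rho)|\le r_0\},
\]
and define the \emph{escape rate} and the \emph{maximal expansion rate} by
\[
\gamma=-\limsup_{t\to\infty}\frac{\log\V(t)}t,\qquad
\Lambda=\lim_{t\to\infty}\frac1t\log\sup_{S^*\R^n}\|d\varphi_t\|.
\]
Neither depends on $r_0$. We assume throughout that some geodesic is trapped. A tube of radius about $e^{-\Lambda t/2}$ around a piece of this geodesic stays bounded for time $t/2$ in both directions, so
\begin{equation}\label{e:range}
0\le\gamma\le(n-1)\Lambda.
\end{equation}
For $n$ odd, the \emph{resonances} are the poles of the meromorphic continuation of $(\Delta-\lambda^2)^{-1}\colon L^2_{\rm comp}\to L^2_{\rm loc}$ from $\im\lambda>0$ to $\mathbb C$.

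\begin{thm}\label{t:gap}
Let $n\ge3$ be odd, and suppose that
\begin{equation}\label{e:condition}
0<\beta<\gamma-\tfrac34(n-1)\Lambda.
\end{equation}
Then only finitely many resonances have $\im\lambda\ge-\beta$. Moreover, for each $\chi\in C_0^\infty(\R^n)$ there is $C$ such that
\begin{equation}\label{e:resolvent}
\|\chi(\Delta-\lambda^2)^{-1}\chi\|_{L^2\to L^2}\le C|\lambda|^{-1+4|\im\lambda|/(3\Lambda)}\log|\lambda|
\end{equation}
when $|\re\lambda|\ge C$ and $-\beta/2\le\im\lambda\le0$.
\end{thm}

On the real axis \eqref{e:resolvent} loses one logarithm compared with the nontrapping bound. Bony, Burq and Ramond \cite{BBR} showed, for semiclassical Schr\"odinger operators, that trapping always costs at least this much.

For uniformly hyperbolic trapped sets, strips go back to Ikawa \cite{Ik} and to Nonnenmacher and Zworski \cite{NZ1}, under a pressure condition. That condition was removed in dimension two by Bourgain and Dyatlov \cite{BD} and by Vacossin \cite{Va}. Smooth normally hyperbolic trapped sets are treated in \cite{WZ,NZ2,Dy1}, and sets homoclinic to a hyperbolic fixed point in \cite{BFRZ}. Where these results apply they generally give more than Theorem~\ref{t:gap}. The new feature here is that the hypothesis involves only the numbers $\gamma$ and $\Lambda$.

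When \eqref{e:condition} fails we can still count resonances. Let $N(R,\beta)$ be the number of them, with multiplicity, such that $R\le\re\lambda\le R+1$ and $\im\lambda\ge-\beta$.

\begin{thm}\label{t:count}
Let $n\ge3$ be odd and $\Lambda>0$. For all $\beta\ge0$ and $\eps>0$ there is $C$ such that
\begin{equation}\label{e:count}
N(R,\beta)\le CR^{\,n-1-\frac43\frac{\gamma-\beta}\Lambda+\eps},\qquad R\ge1.
\end{equation}
\end{thm}

Bounds of this type originate with Sj\"ostrand \cite{Sj}, for hyperbolic trapping. For general trapping the best previous result we know is due to Dyatlov and Galkowski \cite{DG}, who proved \eqref{e:count} for $0\le\beta\le\gamma/2$ with $1$ in place of $\frac43$. By \eqref{e:range} their exponent is never negative, so it never gives a strip. Their theorem covers all manifolds with Euclidean ends and all dimensions, which ours does not.

On convex cocompact hyperbolic manifolds, Dyatlov \cite{Dy2} obtained \eqref{e:count} with $2$ in place of $\frac43$. This corresponds to $\frac12$ in place of $\frac34$ in \eqref{e:condition}. We do not know whether those constants are valid for general trapping, and we do not claim that ours are optimal.

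Both theorems are deduced from the following estimate, which holds in every dimension. For $\phi\in C_0^\infty(\R)$ write $\psi(\zeta)=\int\phi(s)e^{-is\zeta}ds$.

\begin{thm}\label{t:main}
Let $n\ge2$, $\chi\in C_0^\infty(\R^n)$, $\phi\in C_0^\infty(\R)$ and $\Lambda_1>\Lambda$. There is $C_0$, and for each $\ell$ there is $C$, such that
\[
\big\|\chi\,\psi(\sqrt\Delta-R)\,e^{-it\sqrt\Delta}\chi\big\|_{\HS}^2\le C\big(R^{n-1}\V(t-C_0)+R^{-\ell}\big)
\]
whenever $C_0\le t\le\frac4{3\Lambda_1}\log R$.
\end{thm}

The usual Ehrenfest time is $\frac1{2\Lambda}\log R$. After it, a propagated symbol can oscillate on scales finer than $R^{-1/2}$, and two such symbols no longer have an asymptotic composition formula. Propagating in both directions from a midpoint, as in Dyatlov and Guillarmou \cite{DGu} and in \cite{DG}, doubles this time.

To go further we avoid composing two propagated symbols at all. The Weyl symbol of a single propagated observable follows the classical flow until time $\frac2{3\Lambda}\log R$, because the first correction to the Poisson bracket is of third order. This is an observation of Bouzouina and Robert \cite{BR}. The \emph{trace} of a product of two Weyl operators is exactly the integral of the product of their symbols, however rough these are. So we can propagate for time $\frac2{3\Lambda}\log R$ in each direction and then take a trace. Inserting the frequency cutoff of unit width requires a normal form at the midpoint, in which this cutoff also acts on symbols by an exact formula.

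In \S\ref{s:def} we fix notation, and in \S\ref{s:egorov} we prove the form of Egorov's theorem that we need. Theorem~\ref{t:main} is proved in \S\ref{s:main}, and Theorems~\ref{t:count} and~\ref{t:gap} in \S\ref{s:app}. We return to the example in \S\ref{s:example}.

\section{Definitions and notation}\label{s:def}

\begin{itemize}
\item A dilation multiplies $\gamma$, $\Lambda$ and the resonances by the same factor, so we take $r_0=1$. We identify $L^2(\R^n,d\mathrm{vol}_g)$ with $L^2(\R^n,dx)$ by the square root of the density.

\item We put $p=|\xi|_g$, and extend $\varphi_t$ to $T^*\R^n\setminus0$ as the Hamilton flow of $p$. It commutes with dilations in $\xi$. For $r\ge1$ we put
\[
\Omega_r=\{|x|<r,\ 1/2<p<2\}.
\]

\item Let $\V_r$ be defined like $\V$, with radius $r\ge1$. A geodesic which leaves $\{|x|\le r\}$ never returns. Hence $\V_r$ is nonincreasing, and
\begin{equation}\label{e:radius}
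\V_r(t)\le\V(t-4r),\qquad t\ge4r.
\end{equation}

\item For every $\Lambda_2>\Lambda$ we have, on $\{1/4\le p\le4\}$,
\begin{equation}\label{e:flow}
|\D^\alpha\varphi_t|\le C_\alpha e^{|\alpha|\Lambda_2|t|},\qquad|\alpha|\ge1.
\end{equation}
For $|\alpha|=1$ this is the definition of $\Lambda$. For $|\alpha|\ge2$ it follows by induction, using variation of constants in the linearized equation.

\item We put $h=1/R$, and $\Op(a)$ is the semiclassical Weyl quantization on $\R^n$. See \cite{Zw} for the standard calculus. For $a,b\in L^2(\R^{2n})$,
\begin{equation}\label{e:trace}
\|\Op(a)\|_{\HS}^2=(2\pi h)^{-n}\|a\|_{L^2}^2,\qquad
\tr\big(\Op(a)\Op(b)\big)=(2\pi h)^{-n}\int ab\,dx\,d\xi.
\end{equation}

\item An operator is \emph{negligible} if its Hilbert--Schmidt norm is $\Oh(h^\infty)$. We write $A\equiv B$ if $A-B$ is negligible.

\item $S(1)$ denotes the symbols which are bounded with all derivatives, uniformly in $h$. For $0\le\delta<1$, we write $a\in S_\delta$ if $a\in C_0^\infty(\R^{2n})$, the volume of $\supp a$ is bounded uniformly in $h$, and $|\D^\alpha a|\le C_\alpha h^{-\delta|\alpha|}$. Asymptotic sums exist in $S_\delta$ by Borel's lemma, and they do not enlarge a common closed support.

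\item Fix a real $F\in C_0^\infty(\R)$ with $F(s)=\sqrt s$ on $[1/16,16]$, and put
\[
P=F(h^2\Delta),\qquad U(t)=e^{-itP/h}.
\]
The Weyl symbol of $P$ is real and lies in $F(p^2)+hS(1)$. If $b\in C_0^\infty(\Omega_r)$, then $\Op(b)\equiv f(h^2\Delta)\Op(b)$ for some $f\in C_0^\infty((1/4,4))$. Therefore $U(t)\Op(b)\equiv e^{-it\sqrt\Delta}\Op(b)$, uniformly in $t$.
\end{itemize}

\section{Egorov's theorem in the Hilbert--Schmidt norm}\label{s:egorov}

The only compositions we need have one factor in $S(1)$. Write $\#$ for the Weyl product.

\begin{lem}\label{l:comp}
Let $q\in S(1)$ and $a\in S_\delta$, $\delta<1$. Let $r_J$ be the remainder after $J$ terms in the Moyal expansion of $q\#a$ or of $a\#q$. Then
\begin{equation}\label{e:remainder}
\|r_J\|_{L^2}\le C_Jh^J\sum_{|\alpha|=J}\|\D^\alpha a\|_{L^2}.
\end{equation}
Consequently $\Op(q)\Op(a)\equiv\Op(c)$, where $c\in S_\delta$ is supported in $\supp q\cap\supp a$. The same holds for $\Op(a)\Op(q)$.
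\end{lem}

\begin{proof}
Apply Taylor's formula in the Planck constant. This writes $r_J$ as $h^J$ times an integral over $0\le\vartheta\le1$ of a finite sum of Weyl products, taken with Planck constant $\vartheta h$, of $\D^{\alpha'}q$ and $\D^\alpha a$, where $|\alpha|=|\alpha'|=J$. By the Calder\'on--Vaillancourt theorem, the quantizations of $\D^{\alpha'}q$ are bounded on $L^2$ uniformly in $\vartheta h$. By \eqref{e:trace}, each product therefore has $L^2$ norm at most $C\|\D^\alpha a\|_{L^2}$. This proves \eqref{e:remainder}. Its right side is $\Oh(h^{J(1-\delta)})$, so we may take for $c$ an asymptotic sum of the expansion.
\end{proof}

The next lemma is a version of the result of \cite{BR} mentioned in the introduction. We include the proof because we need control of supports and of Hilbert--Schmidt norms.

Let $q(t)=q_0(t)+hq_1(t)$ be real, smooth in $t$ and bounded in $S(1)$, with $q_0$ independent of $h$. Let $U_q(t)$ solve $hD_tU_q+\Op(q)U_q=0$ with $U_q(0)=I$. Let $\kappa_{t,s}$ be the Hamilton flow of $q_0$ from time $s$ to time $t$.

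\begin{lem}\label{l:egorov}
Let $\delta<2/3$ and $0\le t_0\le C\log(1/h)$, and let $m\colon[0,t_0]\to[1,h^{-\delta}]$ be nondecreasing. Suppose that $a\in S_\delta$ satisfies $|\D^\alpha a|\le C_\alpha m(0)^{|\alpha|}$, and that
\[
|\D^\alpha\kappa_{s,t}|\le C_\alpha\big(m(t)/m(s)\big)^{|\alpha|}\quad\text{on }\kappa_{t,0}(\supp a),\qquad 0\le s\le t\le t_0,\ |\alpha|\ge1.
\]
Then, uniformly for $0\le t\le t_0$,
\[
U_q(t)\Op(a)U_q(t)^*\equiv\Op(a_t),\qquad a_t\in S_\delta,\quad\supp a_t\subset\kappa_{t,0}(\supp a).
\]
\end{lem}

\begin{proof}
The terms of even order cancel in a Weyl commutator, so
\[
-\tfrac ih(q\#c-c\#q)\sim-H_{q_0}c+\sum_{k\ge1}L_kc.
\]
Here $L_1=-hH_{q_1}$, and $L_k=0$ for even $k$. For odd $k\ge3$, $L_k$ is $h^{k-1}$ times a differential operator of order $k$ with coefficients in $S(1)$.

Put $\eps=2/3-\delta>0$. Then $1-\delta\ge\eps$, and $k-1-k\delta\ge k\eps$ for $k\ge3$. Hence
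\begin{equation}\label{e:gain}
|\D^\alpha c|\le C_\alpha m(s)^{|\alpha|}\ \text{ for all }\alpha
\quad\Longrightarrow\quad
|\D^\alpha L_kc|\le C_{\alpha k}h^{k\eps}m(s)^{|\alpha|}.
\end{equation}
If such a $c$ is supported in $\kappa_{s,0}(\supp a)$, the chain rule and our hypothesis also give $|\D^\alpha(c\circ\kappa_{s,t})|\le C'_\alpha m(t)^{|\alpha|}$.

Define
\[
a^0_t=a\circ\kappa_{0,t},\qquad
a^j_t=\sum_{k=1}^j\int_0^t(L_ka_s^{j-k})\circ\kappa_{s,t}\,ds,\quad j\ge1.
\]
Each $a^j_t$ is supported in $\kappa_{t,0}(\supp a)$, whose volume is independent of $t$. By induction,
\[
|\D^\alpha a^j_t|\le C_{\alpha j}\big(h^\eps(1+t)\big)^jm(t)^{|\alpha|}.
\]
Let $c_t=\sum_{j<J}a^j_t$, where $J\ge3$. Then $\D_tc_t+\frac ih(q\#c_t-c_t\#q)$ is a sum of terms $-L_ka^j_t$ with $j+k\ge J$, and of Moyal remainders of order $J$ divided by $h$. By \eqref{e:gain} and \eqref{e:remainder}, its $L^2$ norm is $\Oh(h^{J\eps/2})$.

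Conjugation by a unitary operator preserves the Hilbert--Schmidt norm. So Duhamel's formula and \eqref{e:trace} give
\[
\|U_q(t)\Op(a)U_q(t)^*-\Op(c_t)\|_{\HS}\le Ct\,h^{J\eps/2-n/2}.
\]
Now take $a_t\sim\sum_ja^j_t$.
\end{proof}

We use the lemma in two cases.
\begin{enumerate}
\item[(A)] $\Op(q)=\pm P$, the symbol $a\in S_0$ is supported in $\Omega_r$, and $t\le\frac2{3\Lambda_1}\log(1/h)+C$, where $\Lambda_1>\Lambda$. Choose $\Lambda_2\in(\Lambda,\Lambda_1)$ and $\delta\in(\frac{2\Lambda_2}{3\Lambda_1},\frac23)$. By \eqref{e:flow}, the lemma applies for small $h$ with $m(t)=e^{\Lambda_2t}$.
\item[(B)] $q$ is arbitrary, $t=1$, and $a\in S_\delta$ with $\delta<2/3$. The lemma applies with $m=h^{-\delta}$.
\end{enumerate}

\section{The main estimate}\label{s:main}

We first prove a microlocal version of Theorem~\ref{t:main}.

\begin{prop}\label{p:main}
Let $a,b\in C_0^\infty(\Omega_r)$, $\phi\in C_0^\infty(\R)$ and $\Lambda_1>\Lambda$. There is $C_0$ such that for $C_0\le t\le\frac4{3\Lambda_1}\log(1/h)$,
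\[
\big\|\Op(a)\,\psi(\sqrt\Delta-R)\,e^{-it\sqrt\Delta}\Op(b)\big\|_{\HS}^2\le Ch^{1-n}\V(t-C_0)+\Oh(h^\infty).
\]
The estimate is uniform for $\phi$ in bounded subsets of $C_0^\infty(\R)$.
\end{prop}

We use the standard normal form for operators of real principal type \cite[Chapters 11 and 12]{Zw}, in the following unitary version.

\begin{lem}\label{l:normal}
Let $\rho_0\in\overline{\Omega_r}$. There are a neighborhood $O$ of $\rho_0$ and a unitary operator $T$ with the following properties. The operator $T$ is a product of two operators of the form $U_q(1)$. If $\kappa$ is the composition of their classical flows, then the Weyl symbol of $T(P-1)T^*$ is $\xi_1+\Oh(h^\infty)$, with all derivatives, on $\kappa(O)$.
\end{lem}

\begin{proof}
Since $dp(\rho_0)\ne0$, Darboux's theorem gives a germ of a symplectic map $\kappa$ with $\xi_1\circ\kappa=p-1$. Every such germ extends to the time one map of a compactly supported time dependent Hamiltonian $q_0$. After conjugation by $U_{q_0}(1)$, the symbol of $P-1$ is $\xi_1+he$ near $\kappa(\rho_0)$, with $e$ real. We remove $he$ by conjugating with $e^{i\Op(c)}$, where $c\sim\sum h^jc_j$ is real and compactly supported. The $c_j$ are found successively by prescribing $\D_{x_1}c_j$ on a fixed box. Finally, $e^{i\Op(c)}=U_{-hc}(1)$.
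\end{proof}

On $O$ the map $\kappa$ takes $p-1$ to $\xi_1$, and it takes $\varphi_s$ to translation by $s$ in $x_1$.

\begin{proof}[Proof of Proposition~\ref{p:main}]
Choose real $\theta_1,\dots,\theta_J\in C_0^\infty(\R^{2n})$ whose sum is $1$ near $\overline{\Omega_r}$, each supported in a neighborhood $O_j$ as in Lemma~\ref{l:normal}. Put $\theta_0=1-\sum_{j\ge1}\theta_j$. Fix $\sigma>0$ so small that $\varphi_s(\supp\theta_j)\subset O_j$ for $|s|\le\sigma$ and $j\ge1$.

By a partition of unity in $s$ and a bounded shift of $t$, we may assume that $\supp\phi\subset(-\sigma,\sigma)$. Up to a negligible error we may replace $\psi(\sqrt\Delta-R)e^{-it\sqrt\Delta}$ by $\psi_hU(t)$, where
\[
\psi_h=\psi\big((P-1)/h\big)=\int\phi(s)e^{is/h}U(s)\,ds.
\]
With $\tau=t/2$, the operator to be estimated is then $\sum_{j=0}^JQ_j$, where
\[
Q_j=\Op(a)U(\tau)\,\psi_h\Op(\theta_j)\,U(\tau)\Op(b).
\]
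Introduce
\[
\mathcal A(s)=U(-s)\Op(a)^*\Op(a)U(s),\qquad
\mathcal B_j=\Op(\theta_j)U(\tau)\Op(b)\Op(b)^*U(-\tau)\Op(\theta_j).
\]
By case (A) of Lemma~\ref{l:egorov} and by Lemma~\ref{l:comp}, there is $\delta<2/3$ such that for $|s-\tau|\le\sigma$ we have $\mathcal A(s)\equiv\Op(a_s)$ and $\mathcal B_j\equiv\Op(b_j)$. Here $a_s,b_j\in S_\delta$, and
\begin{equation}\label{e:supports}
\supp a_s\subset\varphi_{-s}(\supp a),\qquad
\supp b_j\subset\supp\theta_j\cap\varphi_\tau(\supp b).
\end{equation}
These operators have Hilbert--Schmidt norm $\Oh(h^{-n/2})$. So negligible errors contribute $\Oh(h^\infty)$ to each trace below.

Consider first $j=0$. By \eqref{e:trace}, for $|s-\tau|\le\sigma$,
\[
\|\Op(a)U(s)\Op(\theta_0)U(\tau)\Op(b)\|_{\HS}^2=\tr\big(\mathcal A(s)\mathcal B_0\big)=(2\pi h)^{-n}\int a_sb_0+\Oh(h^\infty).
\]
A trajectory which lies in $\Omega_r$ at times $-\tau$ and $s$ lies there at time $0$, and $\theta_0$ vanishes near $\overline{\Omega_r}$. So $a_sb_0=0$ by \eqref{e:supports}. Integrating in $s$ shows that $Q_0$ is negligible.

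Now let $j\ge1$, and let $T$ and $\kappa$ be associated with $O_j$. We have
\[
\|Q_j\|_{\HS}^2=\tr\big(\mathcal A(\tau)\,\psi_h\mathcal B_j\psi_h^*\big).
\]
By case (B) of Lemma~\ref{l:egorov}, $T\mathcal A(\tau)T^*\equiv\Op(a')$ and $T\mathcal B_jT^*\equiv\Op(b')$. The symbols $a',b'\in S_\delta$ are supported in the images under $\kappa$ of the sets in \eqref{e:supports}.

For $|s|\le\sigma$, the translate $b'(x-se_1,\xi)$ is supported in $\kappa(O_j)$. By Lemmas~\ref{l:normal} and~\ref{l:comp}, the operator
\[
\big(T(P-1)T^*-hD_{x_1}\big)e^{-isD_{x_1}}\Op(b')
\]
is therefore negligible. Duhamel's formula gives $T\psi_hT^*\Op(b')\equiv\psi(D_{x_1})\Op(b')$, and the corresponding statement holds for the adjoint acting on the right. Thus
\[
\|Q_j\|_{\HS}^2=\tr\big(\Op(a')\,\psi(D_{x_1})\Op(b')\psi(D_{x_1})^*\big)+\Oh(h^\infty).
\]

The Weyl symbol of the product of the last three factors can be computed exactly. Comparing Schwartz kernels shows that
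\[
e^{-i(v+u/2)D_{x_1}}\Op(b')\,e^{i(v-u/2)D_{x_1}}=\Op\big(e^{-iu\xi_1/h}\,b'(x-ve_1,\xi)\big).
\]
Hence that symbol is
\[
\int\omega(v,\xi_1/h)\,b'(x-ve_1,\xi)\,dv,\qquad
\omega(v,\eta)=\int\phi(v+u/2)\overline{\phi(v-u/2)}\,e^{-iu\eta}\,du.
\]
The function $\omega$ is supported in $|v|\le\sigma$, and $|\omega(v,\eta)|\le C(1+\eta^2)^{-1}$.

Apply \eqref{e:trace} and change variables by $\kappa$. The symbols $a'$ and $b'$ are bounded, so
\[
\|Q_j\|_{\HS}^2\le Ch^{-n}\int_{-\sigma}^\sigma\int_{\varphi_{-\tau}(\Omega_r)\cap\varphi_{\tau+v}(\Omega_r)}
\frac{dx\,d\xi}{1+(p-1)^2/h^2}\,dv+\Oh(h^\infty).
\]
The domain of the inner integral is the part with $1/2<p<2$ of a conic set. Its section $p=1$ has Liouville measure at most $\V_r(2\tau+v)$. Since $dx\,d\xi=p^{n-1}dp\,d\mu$, the integral in $p$ contributes a factor $\Oh(h)$. We obtain
\[
\|Q_j\|_{\HS}^2\le Ch^{1-n}\V_r(t-\sigma)+\Oh(h^\infty),
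\]
and \eqref{e:radius} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Take $f\in C_0^\infty((1/4,4))$ equal to $1$ near $1$. The function $\psi$ is Schwartz, so $(1+\Delta)^n(1-f(h^2\Delta)^2)\psi(\sqrt\Delta-R)$ has norm $\Oh(h^\infty)$. Also $\chi(1+\Delta)^{-n}$ is Hilbert--Schmidt. We may therefore insert $f(h^2\Delta)$ next to each factor $\chi$, with negligible error. For large $r$ and a suitable real $a\in C_0^\infty(\Omega_r)$, we have $\chi f(h^2\Delta)\equiv\chi f(h^2\Delta)\Op(a)$. Use this identity and its counterpart on the right, and apply Proposition~\ref{p:main}.
\end{proof}

\section{Application to resonances}\label{s:app}

In this section $n\ge3$ is odd.

\subsection{The Lax--Phillips semigroup}

Let $\Hc$ be the space of Cauchy data of finite energy. Let $W(t)$ and $W_0(t)$ be the wave groups of $g$ and of the Euclidean metric. We use the following results of Lax and Phillips \cite{LP}; see also \cite{SZ} for general compactly supported perturbations. There are closed orthogonal subspaces $D_\pm\subset\Hc$, with $\Pi_\pm$ the orthogonal projections onto $D_\pm^\perp$, such that for $t\ge0$:
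\begin{enumerate}
\item If $f\in D_\pm$, then $W(\pm t)f=W_0(\pm t)f$ lies in $D_\pm$ and vanishes in $\{|x|<1+t\}$.
\item $W(t)$ and $W_0(t)$ preserve $D_-^\perp$, and $W_0(2)D_-^\perp\subset D_+$.
\item The operators $Z(t)=\Pi_+W(t)\Pi_-$ vanish on $D_+\oplus D_-$. On its orthogonal complement they form a contraction semigroup $e^{-itG}$. The nonzero resonances are the eigenvalues of $G$, with the same multiplicities.
\end{enumerate}
Put $M=W(2)-W_0(2)$. As in \cite{LP}, properties (1) and (2) give
\begin{equation}\label{e:factor}
Z(2)=\Pi_+M\Pi_-,\qquad Z(t+4)=\Pi_+MW(t)M\Pi_-,\quad t\ge0.
\end{equation}

For $\Omega\subset\R^n$, let $\E_\Omega(u_0,u_1)=1_\Omega(du_0,u_1)$, regarded as an element of $L^2$. By finite speed of propagation, $Mf$ is supported in $\{|x|\le3\}$, and $Mf=0$ if $\E_{\{|x|\le3\}}f=0$. With a cutoff and Poincar\'e's inequality this gives
\begin{equation}\label{e:Mlocal}
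\|Mf\|+\|M^*f\|\le C\|\E_{\{|x|\le4\}}f\|.
\end{equation}

The map $(u_0,u_1)\mapsto2^{-1/2}(\sqrt\Delta u_0+iu_1,\sqrt\Delta u_0-iu_1)$ identifies $\Hc$ with $L^2\oplus L^2$, and $W(t)$ with $e^{-it\sqrt\Delta}\oplus e^{it\sqrt\Delta}$. For $\supp\phi\subset[0,1]$ put
\[
\Psi=\int\phi(s)e^{iRs}W(s)\,ds=\psi(\sqrt\Delta-R)\oplus\psi(-\sqrt\Delta-R).
\]
Fix a large $r$ and real symbols $a,a',\tilde a\in C_0^\infty(\Omega_r)$ such that:
\begin{itemize}
\item $a=1$ near $\{|x|\le4,\ p=1\}$;
\item $a'=1$ near $\bigcup_{0\le s\le1}\varphi_s(\supp a)$;
\item $\tilde a=1$ near $\supp a'$.
\end{itemize}
Put $X=\Op(a)\oplus0$, and define $X'$ and $\tilde X$ similarly.

For $f\in C_0^\infty((0,\infty))$, the operator $d\Delta^{-1/2}f(h^2\Delta)$ is pseudodifferential with symbol in $S(1)$. The parts of $\Psi$ and $\Psi^*$ at frequencies away from $R$ are $\Oh(h^\infty)$ and smoothing, as in the proof of Theorem~\ref{t:main}. By disjointness of supports, the operators
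\[
\E_{\{|x|\le4\}}(1-X)\Psi,\qquad\E_{\{|x|\le4\}}(1-X)\Psi^*,\qquad\E_{\{|x|\ge r\}}X,\qquad\E_{\{|x|\ge r\}}\tilde X
\]
are thus negligible. From the first two, \eqref{e:Mlocal}, and the ordinary Egorov theorem for bounded times, we get
\begin{equation}\label{e:cutoffs}
M\Psi\equiv MX\Psi,\qquad\Psi M\equiv\Psi XM,\qquad\Psi X\equiv X'\Psi X.
\end{equation}
For $\tau\ge r$, property (1) says that $W(\pm\tau)D_\pm$ consists of data vanishing in $\{|x|<r\}$. So the last two give
\begin{equation}\label{e:projections}
\Pi_-W(\tau)\tilde X\equiv W(\tau)\tilde X,\qquad X\Psi W(\tau)\Pi_+\equiv X\Psi W(\tau).
\end{equation}

\subsection{Proof of Theorem~\ref{t:count}}

Fix $\Lambda_1>\Lambda$ and $\gamma_1<\gamma$, and define $\tau$ by $2\tau+4=\frac4{3\Lambda_1}\log R$. Take $\phi\ge0$ with $\int\phi=1$, supported in $[0,1]$ and so close to $0$ that $|\psi(\zeta)|\ge1/2$ for $|\zeta|\le1+\beta$. By \eqref{e:factor},
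\[
Y:=\int\phi(s)e^{iRs}Z(\tau+4+s)\,ds=\Pi_+M\Psi W(\tau)M\Pi_-.
\]
Each resonance $\lambda$ gives $Y$ the eigenvalue $e^{-i(\tau+4)\lambda}\psi(\lambda-R)$, and multiplicities add. Writing $\nu_k$ for the nonzero eigenvalues of $Y$, with algebraic multiplicity, we have
\begin{equation}\label{e:eigen}
N(R,\beta)\le Ce^{2\beta\tau}\sum_k|\nu_k|^2.
\end{equation}

We will bound this sum by the norm of the propagator at time $2\tau+4$, rather than at time $\tau$. The reason this is possible is that the range of $Y$ is already localized to trajectories which have survived for time $\tau$. This way of using outgoing localization comes from Dyatlov and Zahl \cite{DZ}, and is also used in \cite{Dy2,DG}.

Put
\[
A=W(\tau)\tilde XW(-\tau),\qquad B_1=\Pi_+MA,\qquad B_2=X\Psi W(\tau)M\Pi_-.
\]
By case (A) of Lemma~\ref{l:egorov}, $W(-\tau)XW(\tau)$ has a symbol in $S_\delta$, up to a negligible error. Since $\supp(1-\tilde a)\cap\supp a'=\emptyset$, two applications of Lemma~\ref{l:comp} give
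\[
(1-A)XW(\tau)X'=W(\tau)(1-\tilde X)\,W(-\tau)XW(\tau)\,X'\equiv0.
\]
By \eqref{e:cutoffs}, $B_2\equiv XW(\tau)X'\Psi XM\Pi_-$, and so $B_2\equiv AB_2$. Hence
\[
Y\equiv\Pi_+MB_2\equiv B_1B_2.
\]

In the opposite order, \eqref{e:projections}, \eqref{e:factor} and $Z(2)^2=Z(4)$ give
\begin{align*}
B_2B_1&=X\Psi W(\tau)\,M\Pi_-\Pi_+M\,W(\tau)\tilde XW(-\tau)\\
&\equiv X\Psi W(\tau)\,Z(4)\,W(\tau)\tilde XW(-\tau)\\
&\equiv X\Psi W(2\tau+4)\tilde X\,W(-\tau).
\end{align*}
By Proposition~\ref{p:main},
\begin{equation}\label{e:B2B1}
\|B_2B_1\|_{\HS}^2\le CR^{n-1}e^{-2\gamma_1\tau}.
\end{equation}

It remains to deal with the negligible error $E=Y-B_1B_2$. For $\eta>0$, factor $Y$ through $\Hc\oplus\Hc$ as
\[
Y=\begin{pmatrix}B_1&\eta\end{pmatrix}\begin{pmatrix}B_2\\ \eta^{-1}E\end{pmatrix}.
\]
Reversing the factors does not change the nonzero eigenvalues or their algebraic multiplicities. So the $\nu_k$ are the nonzero eigenvalues of
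\[
\begin{pmatrix}B_2B_1&\eta B_2\\ \eta^{-1}EB_1&E\end{pmatrix}.
\]
We have $\|B_1\|\le C$ and $\|B_2\|_{\HS}\le Ch^{-n/2}$. Take $\eta=h^\ell$ with $\ell$ large. Weyl's inequality bounds $\sum|\nu_k|^2$ by the squared Hilbert--Schmidt norm of this matrix, and so by the right side of \eqref{e:B2B1}. Together with \eqref{e:eigen} this gives
\[
N(R,\beta)\le CR^{n-1}e^{-2(\gamma_1-\beta)\tau}\le C'R^{\,n-1-\frac43\frac{\gamma_1-\beta}{\Lambda_1}}
\]
for large $R$. Taking $\gamma_1$ close to $\gamma$ and $\Lambda_1$ close to $\Lambda$ proves the theorem.

\subsection{Proof of Theorem~\ref{t:gap}}

By \eqref{e:range} and \eqref{e:condition} we have $\Lambda>0$, and the exponent in \eqref{e:count} is negative for small $\eps$. So $N(R,\beta)=0$ for large $R$. Resonances are discrete and symmetric under $\lambda\mapsto-\overline\lambda$, which proves the first assertion.

For \eqref{e:resolvent} we may assume, after a dilation, that $\supp\chi\subset\{|x|<1\}$. By symmetry we may take $\lambda=R-i\nu$ with $R$ large and $0\le\nu\le\beta/2$. Choose $\gamma_1<\gamma$ and $\Lambda_1>\Lambda$ with $\beta<\gamma_1-\frac34(n-1)\Lambda_1$. Let $t=\frac4{3\Lambda_1}\log R$, take $\phi$ as above, and put
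\[
Y_\lambda=\int\phi(s)\,e^{i\lambda(t+4+s)}Z(t+4+s)\,ds.
\]
Apply \eqref{e:factor}, \eqref{e:cutoffs} and Proposition~\ref{p:main}, with $\phi(s)e^{\nu s}$ in place of $\phi$. This gives
\[
\|Y_\lambda\|^2\le Ce^{\beta t}R^{n-1}e^{-\gamma_1t},
\]
which tends to $0$ as $R\to\infty$. On the space where $G$ acts,
\[
I-Y_\lambda=i(G-\lambda)\int\phi(s)\int_0^{t+4+s}e^{i\lambda s'}Z(s')\,ds'\,ds,
\]
and the factors commute. Since $Z$ is a contraction semigroup, $\|(G-\lambda)^{-1}\|\le Cte^{\nu t}$ for large $R$.

For $f\in L^2$, the data $(0,\chi f)$ are orthogonal to $D_\pm$, and $Z(s)(0,\chi f)=W(s)(0,\chi f)$ in $\{|x|<1\}$. Take the Fourier--Laplace transform in $s$ of the second component, first for $\im\lambda>0$, and then continue meromorphically. This gives
\[
|\lambda|\,\|\chi(\Delta-\lambda^2)^{-1}\chi\|\le C\|(G-\lambda)^{-1}\|,
\]
and \eqref{e:resolvent} follows.

\section{An example}\label{s:example}

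We check \eqref{e:condition} for the metric \eqref{e:example} and its perturbations. Let $L$ be the angular momentum conjugate to $\theta$. Geodesics with $L=0$ are Euclidean straight lines. If $L\ne0$, then
\[
\ddot y=L^2w^{-3}\D_yw\ge0,\qquad\ddot z=L^2w^{-3}\D_zw.
\]
On a trapped geodesic $y$ is bounded and convex, hence constant. This forces $\D_yw=0$, that is $(y,z)=(1,0)$. So the trapped set $K_0$ consists of this circle with its two orientations. Along it the linearized equations are $\ddot y=0$ and $\ddot z=z$, and the first shows that $K_0$ is not hyperbolic.

Fix a small $\eps>0$. Let $g$ be a metric which is invariant under $z\mapsto-z$, agrees with $g_0$ outside a fixed ball, and is sufficiently close to $g_0$ in $C^\infty$. By compactness, a geodesic segment of $g$ contained in that ball lies in a prescribed small neighborhood of $K_0$, except for intervals of bounded length at its two ends. In this neighborhood the linearized flow is close to that of $g_0$ along $K_0$, and outside the ball it grows only linearly. So $\Lambda\le1+\eps$.

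By the symmetry in $z$, the variables $z_\pm=z\pm\dot z$ satisfy
\[
\dot z_\pm=\pm z_\pm+\Oh\big(\eps(|z_+|+|z_-|)\big)
\]
in the same neighborhood. A trajectory which stays there for $|s|\le t/2$ therefore has $|z|+|\dot z|\le Ce^{-(1-C\eps)t/2}$ at $s=0$. Since $(z,\dot z)$ has $2(n-2)$ components, we obtain $\gamma\ge(1-C\eps)(n-2)$. Thus
\[
\gamma-\tfrac34(n-1)\Lambda\ge\frac{n-5}4-C\eps.
\]
For odd $n\ge7$ and any $\beta<(n-5)/4$, Theorem~\ref{t:gap} applies to every such $g$ close enough to $g_0$ which has a trapped geodesic. Apart from its size, the perturbation of the metric on the surface $\{z=0\}$ is unrestricted.

\end{document}
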